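\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{The existence of block designs with large blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $2\le k\le v/2$. We prove that a $(v,k,\lambda)$ block design exists whenever the divisibility conditions hold and $\lambda\ge Cv\log v$, where $C$ is an absolute constant. As a threshold valid for all $k$, this is best possible apart from the logarithm. It follows that for every $v$, and for all but $v^{1/2+o(1)}$ block sizes $k$, the divisibility conditions are sufficient for \emph{every} $\lambda$. The new feature is that the number of blocks may be far smaller than the number of pairs to be balanced.
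\end{abstract}

\section{Introduction}

\subsection{Block designs}

Let $2\le k<v$ and $\lambda\ge1$ be integers. A \emph{$(v,k,\lambda)$-design}, or balanced incomplete block design, is a sequence $B_1,\dots,B_b$ of $k$-subsets of $[v]=\{1,\dots,v\}$, called blocks, such that every pair of points lies in exactly $\lambda$ blocks. As usual, a block may be repeated. By double counting, every point lies in the same number $r$ of blocks, and
$$r=\frac{\lambda(v-1)}{k-1},\qquad b=\frac{vr}{k}.$$
The triple $(v,k,\lambda)$ is \emph{admissible} if these two numbers are integers. The basic problem of the subject is to decide which admissible triples come from designs \cite{CD}.

\subsection{Large blocks}

For small blocks there is a satisfactory answer. Wilson \cite{W75} proved that admissibility is sufficient when $k$ and $\lambda$ are fixed and $v$ is large. This was extended from pairs to $t$-sets by Keevash \cite{Ke}, and by a different method by Glock, K\"uhn, Lo and Osthus \cite{GKLO}.

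These theorems say nothing when $k$ is comparable to $v$, which is the situation for most pairs $(v,k)$. There are many algebraic constructions in this range, but they need $v$ or $k$ to have a special form. The general theorems need $\lambda$ to be very large. Nevertheless, counting degrees of freedom suggests the following principle.

\medskip
\noindent{\bf P:} \emph{When the blocks are large, admissibility is sufficient unless the number of blocks is close to the number of points.}
\medskip

In this paper we prove {\bf P}, where ``close'' means within a factor $O(\log v)$. The difficulty is that there are $\binom v2$ equations to satisfy and only about $v\log v$ blocks. We deal with about $v$ equations at a time. Each such step is a Littlewood--Offord problem, and we solve it by a Fourier argument that resembles the division into rich and poor vectors that Tao and Vu \cite{TV} used to bound the condition number of a randomly perturbed matrix (see Section \ref{sec:key}).

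\subsection{A necessary assumption}\label{sec:nec}

Replacing each block by its complement turns a $(v,k,\lambda)$-design with $k\le v-2$ into a $(v,v-k,b-2r+\lambda)$-design, and this change of parameters preserves admissibility. So we may assume that $k\le v/2$.

Some lower bound on $\lambda$ is also needed, because every design satisfies Fisher's inequality $b\ge v$. For even $u$, the triple
$$v=4u^2,\qquad k=2u^2-u,\qquad \lambda=(u^2-u)/2$$
is admissible, with $r=k/2$ and $b=v/2$. There is no such design, although $\lambda=(1/8-o(1))v$. Thus a threshold for $\lambda$ that works for all $k$ must be at least linear in $v$.

\section{The results}

\subsection{Very many blocks}

Graver and Jurkat \cite{GJ} and Wilson \cite{W73} showed that admissibility is sufficient once $\lambda$ is large enough in terms of $v$ and $k$. The closest earlier result that we know is due to Kuperberg, Lovett and Peled \cite{KLP}. They use a local limit theorem for all $\binom v2$ pair counts at once, and obtain a design whenever $b$ and $\binom vk-b$ exceed a large fixed power of $v$. Their designs have no repeated blocks, and their theorem also covers $t$-designs. The same Fourier method had been used by de Launey and Levin \cite{dLL} to count partial Hadamard matrices. There the recent work of Davis \cite{Da} needs the number of columns to be at least cubic in the number of rows.

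The value $\lambda=k(k-1)$ is always admissible, and it gives $b=v(v-1)$. So the smallest admissible $\lambda$ always lies below the range of these methods.

\subsection{Few blocks}

\begin{theorem}\label{thm:exist}
There is an absolute constant $C$ with the following property. If $(v,k,\lambda)$ is admissible, $2\le k\le v/2$ and $\lambda\ge Cv\log v$, then a $(v,k,\lambda)$-design exists.
\end{theorem}

For most block sizes, even the smallest admissible $\lambda$ is above this threshold. For these block sizes the existence problem is solved completely.

\begin{corollary}\label{cor:almost}
For every $v$, all but at most $v^{1/2+o(1)}$ of the integers $2\le k<v$ have the following property: a $(v,k,\lambda)$-design exists if and only if $(v,k,\lambda)$ is admissible.
\end{corollary}

Here are some special cases of Theorem \ref{thm:exist}.
\begin{itemize}
\item (Dense designs) If $\alpha v\le k\le v/2$, then admissibility is sufficient as soon as $b\ge 2C\alpha^{-2}v\log v$. This is {\bf P}.
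\item (Affine parameters) A $(v,k,k(k-1))$-design exists whenever $k\le v/2$ and $k(k-1)\ge Cv\log v$. When $v$ is a prime power, such designs come from the affine group (see also \cite{W72}). Here $v$ is arbitrary.
\item (Hadamard parameters) For $n\ge2$, a $(4n-1,2n-1,j(n-1))$-design exists for every $j\ge C'\log n$, with $C'$ absolute. The case $j=1$ would be the Hadamard conjecture.
\end{itemize}

\subsection{The general result}

Our proof produces many designs. Put
$$\omega:=\frac{v\log\lambda}{\lambda}.$$

\begin{theorem}[Main Theorem]\label{thm:main}
There are absolute constants $\omega_0,C_0>0$ with the following property. If $(v,k,\lambda)$ is admissible, $2\le k\le v/2$, $\lambda\ge2$ and $\omega\le\omega_0$, then the number of $(v,k,\lambda)$-designs is at least
$$\binom vk^{(1-C_0\omega)b}.$$
\end{theorem}

\begin{remark}
There are only $\binom vk^b$ sequences of $b$ blocks. So the theorem determines the logarithm of the number of designs asymptotically whenever $\lambda/(v\log v)\to\infty$.
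\end{remark}

\section{Proof of Theorem \ref{thm:exist} and Corollary \ref{cor:almost}}

The function $(\log x)/x$ decreases for $x\ge3$. Hence $\lambda\ge Cv\log v$ implies $\omega\le(\log C+2\log v)/(C\log v)$, which is at most $\omega_0$ if $C$ is large. So Theorem \ref{thm:exist} follows from Theorem \ref{thm:main}.

For the corollary, it is enough by complementation to count the exceptional $k\le v/2$. Such a $k$ has an admissible $\lambda<Cv\log v$. Let $d=\gcd(k(k-1),v(v-1))$. Since $b$ is an integer, $k(k-1)/d$ divides $\lambda$, and so $k\le1+\sqrt{Cdv\log v}$.

The congruence $k(k-1)\equiv0\pmod d$ has two solutions modulo each prime power exactly dividing $d$, hence $v^{o(1)}$ solutions modulo $d$. Thus each $d$ accounts for at most
$$v^{o(1)}\big(2+\sqrt{Cv\log v/d}\,\big)\le v^{1/2+o(1)}$$
values of $k$. Finally, $v(v-1)$ has $v^{o(1)}$ divisors. \qed

\section{Key ingredients}\label{sec:key}

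From now on the hypotheses of Theorem \ref{thm:main} hold and $\omega_0$ is sufficiently small. All implied constants are absolute. Note that $\lambda$ is large, that $4\le v\le\lambda\le b$, and that $bk\le\lambda^3$. We often use the fact that a factor $\lambda^{O(v)}=e^{O(\omega\lambda)}$ is negligible against $e^{-\Omega(\lambda)}$. We write $|\cdot|$ for the Euclidean norm and $\|x\|$ for the distance from a real number $x$ to $\Z$.

\subsection{Rich and poor frequencies}

Our basic operation takes two points $i,j$ and looks at the blocks that contain exactly one of them. In each such block we choose again which of the two points to use. (This is a familiar step in the sampling of $0/1$ matrices \cite{Ve}.) The choices are signs, and prescribing the new pair counts means prescribing the value of a signed sum of vectors. The probability that random signs give this value is an integral of a product of cosines.

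Tao and Vu \cite{TV} call a vector rich if a signed sum of its coordinates has a large atom, and poor otherwise. They show that a rich vector splits into a sparse part and a small part, and they remove the bad vectors by a union bound whose cost is negligible against an exponentially small probability. We make a similar division of the frequencies in the integral. A frequency is rich if the product of cosines is not exponentially small. We show that every rich frequency is a point of one fixed sparse lattice plus a small vector. The resulting condition is akin to the least common denominator of Rudelson and Vershynin \cite{RV}.

Signed sums with a prescribed value have also been studied in discrepancy theory, for \emph{independent} random vectors. Fourier arguments \cite{HR,FS} need at least quadratically many vectors, while the second moment method \cite{AN} reaches our scale. Our vectors depend on all earlier steps. So we need a deterministic criterion, together with a proof that it survives repeated use.

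\subsection{An inverse theorem on the slice}

Fix distinct points $i,j$, and put
$$J=[v]\setminus\{i,j\},\qquad N=v-2,\qquad s=k-1,\qquad p=s/N\le1/2 .$$
The \emph{slice} is the set of vectors $z\in\{0,1\}^J$ with exactly $s$ ones. Let $\one$ be the all-ones vector and $\uu=\one/\sqrt N$, and write $\theta^\perp$ for the component of $\theta$ orthogonal to $\uu$. Let $A$ be the symmetric linear map that fixes $\uu^\perp$ pointwise and multiplies $\uu$ by $s^{-1/2}$. For $z$ in the slice put $h(z)=Az$. Then
\begin{equation}\label{eq:h}
|h(z)|^2\le k,\qquad \theta\cdot h(z)=\theta^\perp\cdot z+\sqrt p\,(\theta\cdot\uu).
\end{equation}

Let $\Gamma$ be the lattice generated by the $h(z)$. It has full rank and contains every integer vector with coordinate sum zero. Let $\Gamma^*$ be its dual lattice, and let $\|\theta\|_*$ be the distance from $\theta$ to $\Gamma^*$. We record two facts.
\begin{itemize}
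\item $\Gamma^*$ contains $A^{-1}\Z^J$. In particular its covolume is at most $\sqrt s\le\lambda$.
\item Every non-zero $\theta\in\Gamma^*$ has $|\theta|\ge1/\sqrt2$. Indeed, the differences $\theta_l-\theta_{l'}$ are integers. If they all vanish, then $\sqrt p\,|\theta|$ is a positive integer by \eqref{eq:h}.
\end{itemize}

\begin{lemma}[Inverse theorem]\label{lem:inverse}
If $z$ is uniform on the slice, then for every $\theta\in\R^J$,
$$\beta:=\E\sin^2(\pi\theta\cdot h(z))\ge\frac p{25}\min(1,\|\theta\|_*^2).$$
\end{lemma}

\begin{proof}
We may assume that $\beta\le1/24$. Generate $z$ by choosing $s$ disjoint pairs $(l_q,l_q')$ in $J$ at random, and then one element of each pair at random. Put $X_q=\|\theta_{l_q}-\theta_{l'_q}\|^2$, $Y=\sum_qX_q$ and $\sigma=\E X_1$. Since $h(z)-z$ does not depend on $z$, and $|\cos\pi x|\le e^{-\|x\|^2}$, we have
$$1-2\beta\le|\E e^{2\pi\mathrm{i}\theta\cdot z}|\le\E e^{-Y}\le\E\frac1{1+Y}.$$
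If $s\ge2$, then $N\ge4$ and $\E X_1X_2\le\frac{N(N-1)}{(N-2)(N-3)}\sigma^2\le6\sigma^2$. So in all cases $\E Y^2\le s\sigma+6(s\sigma)^2$. By Cauchy--Schwarz,
$$2\beta\ge\E\frac Y{1+Y}\ge\frac{(\E Y)^2}{\E Y+\E Y^2}\ge\frac{s\sigma}{2+6s\sigma},$$
which gives $s\sigma\le8\beta$.

By averaging, some $l_0$ satisfies $\sum_l\|\theta_l-\theta_{l_0}\|^2\le N\sigma\le8\beta/p$. So $\theta$ is the sum of an integer vector, a multiple of $\one$, and a vector $\xi$ with $|\xi|^2\le8\beta/p$. Hence there is $\gamma\in[-1/2,1/2]$ such that
$$\theta\cdot h(z)\equiv\xi^\perp\cdot z+\gamma\pmod1\quad\text{for all $z$ in the slice.}$$
Now $\E(\xi^\perp\cdot z)^2=p\frac{N-s}{N-1}|\xi^\perp|^2\le8\beta$ and $\E\|\theta\cdot h(z)\|^2\le\beta/4$. It follows that $\gamma^2\le17\beta$. The vector $\theta'=\xi^\perp+\gamma p^{-1/2}\uu$ satisfies $\theta-\theta'\in\Gamma^*$ by \eqref{eq:h}, and $|\theta'|^2\le25\beta/p$.
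\end{proof}

\begin{lemma}\label{lem:tail}
If $z$ is uniform on the slice, $|\theta|=1$ and $t\ge8$, then $\P(|\theta\cdot h(z)|>t)\le3pe^{-t^2/4}$.
\end{lemma}

\begin{proof}
Let $w\in\{0,1\}^J$ have independent coordinates with mean $p$. On any fixed set of coordinates, $z$ is at most as likely as $w$ to be all ones, and likewise to be all zeros. Expanding the product gives $\E e^{y\cdot z}\le\E e^{y\cdot w}$ whenever the coordinates of $y$ are all non-negative or all non-positive. Put $X=\theta^\perp\cdot z$. Splitting $\theta^\perp$ into its positive and negative parts and using Cauchy--Schwarz, we get
$$\E e^{xX}\le\big(\E e^{2x\theta^\perp\cdot w}\big)^{1/2}\le\min\Big(e^{x^2/4},\ \exp\big(\tfrac12pe^{2|x|}\big)\Big).$$
The last step uses the bounds of Hoeffding and Bennett for the centered sum $\theta^\perp\cdot w$.

Taking $|x|=2t$ gives $\P(|X|>t)\le2e^{-t^2}$. Taking $e^{2|x|}=1/p$ gives $\P(|X|>t)\le4p^2$ for $t\ge4$. The geometric mean of these bounds is at most $3pe^{-t^2/2}$. Finally, $|\theta\cdot h(z)|\le|X|+1$ by \eqref{eq:h}.
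\end{proof}

\subsection{Log-concave measures}

The small frequencies will be handled with the following standard result. It is the logarithmic Sobolev inequality for uniformly log-concave measures combined with the Herbst argument; see \cite{BL,Le}.

\begin{theorem}\label{thm:conc}
Let $\nu$ be a probability measure on a convex body with density $e^{-U}$, where $\nabla^2U\succeq\kappa I$ and $\kappa>0$. If $f$ is $\ell$-Lipschitz on the body, then $\E_\nu e^{f-\E_\nu f}\le e^{\ell^2/(2\kappa)}$.
\end{theorem}

We also use the following remark. Let $\Sigma$ be a matrix with $0\preceq\Sigma\preceq I/4$, and let $Y$ be a random vector with $\E e^{w\cdot Y}\le e^{w^T\Sigma w/2}$ for all $w$. Averaging over $w=\sqrt2\gamma$, with $\gamma$ standard Gaussian, gives
\begin{equation}\label{eq:square}
\E e^{|Y|^2}\le\det(I-2\Sigma)^{-1/2}\le e^{2\operatorname{tr}\Sigma}.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}

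A \emph{configuration} is a sequence $\BB=(B_1,\dots,B_b)$ of $k$-subsets of $[v]$ in which every point lies in exactly $r$ blocks. Its \emph{error matrix} $E$ has zero diagonal, and for $i\neq j$ the entry $E_{ij}$ is the number of blocks containing $\{i,j\}$, minus $\lambda$. Since $(k-1)r=(v-1)\lambda$, this matrix belongs to the set $\mathcal E$ of symmetric integer matrices with zero diagonal and zero row sums. The configuration is a design exactly when $E=0$. Put $\Phi(E)=\sum_{i<j}E_{ij}^2$.

A \emph{move} on the pair $\{i,j\}$ is specified by a vector $\delta\in\Z^J$ with coordinate sum zero. It changes $E\in\mathcal E$ into the matrix $E'\in\mathcal E$ with
$$E'_{il}=E'_{li}=E_{il}-\delta_l,\qquad E'_{jl}=E'_{lj}=E_{jl}+\delta_l\qquad(l\in J),$$
all other entries being unchanged. The \emph{target} of the move is the vector $d=(E'_{il}-E'_{jl})_{l\in J}$, whose coordinate sum is zero. The move is \emph{light} if $|d|^2\le100v$. This condition concerns only the outcome, so $\delta$ itself may be large.

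A block is \emph{active} for $\{i,j\}$ if it contains exactly one of $i,j$. Let $S$ be the set of indices of the active blocks. For $a\in S$, the indicator vector $z_a$ of $B_a\cap J$ lies in the slice, and we put $h_a=h(z_a)$. Fix the constants
$$c=10^{-5},\qquad\eta=10^{-9},\qquad R=200.$$

\begin{definition}
A configuration is \emph{regular} if the following hold for every pair $\{i,j\}$.
\begin{itemize}
\item (no extra rich frequencies) For all $\theta\in\R^J$,
\begin{equation}\label{eq:R1}
D(\theta):=\sum_{a\in S}\sin^2(\pi\theta\cdot h_a)\ge c\lambda\min(1,\|\theta\|_*^2).
\end{equation}
\item (few outliers) For all unit vectors $\theta\in\R^J$,
\begin{equation}\label{eq:R2}
\sum_{a\in S}\big((\theta\cdot h_a)^2-R\big)_+\le\eta\lambda .
\end{equation}
\end{itemize}
\end{definition}

\begin{remark}
The numerical values of these constants are of no importance.
\end{remark}

For a non-negative function $F$ on $k$-subsets, let $\|F\|_L$ be its $L$-th power norm with respect to the uniform probability measure. For a transposition $\tau$ of $[v]$, put
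$$F^\tau(B)=\Big(\frac{F(B)^L+F(\tau B)^L}2\Big)^{1/L},\qquad\text{so that}\qquad\|F^\tau\|_L=\|F\|_L .$$
We take $L\in(1,2]$ with $1-1/L=C_1\omega$, where $C_1$ is a large absolute constant. The theorem is a consequence of three lemmas.

\begin{lemma}[Removing the error]\label{lem:plan}
\begin{itemize}
\item[(i)] To each $E\in\mathcal E$ and each pair one can assign a light move, called the averaging move, such that $\E\Phi(E')\le(1-2/v)\Phi(E)+v/2$ when the pair is uniformly random.
\item[(ii)] If $E\in\mathcal E$ and $\Phi(E)\le v^2$, then $E$ can be changed into $0$ by $O(v)$ light moves.
\end{itemize}
\end{lemma}

\begin{lemma}[Regularity]\label{lem:reg}
Let $\BB$ be a random configuration defined on an event $\mathcal R$. Suppose that $\E\,1_{\mathcal R}\prod_aF(B_a)\le K\|F\|_2^b$ for all non-negative $F$. Then
$$\P(\mathcal R\text{ holds and }\BB\text{ is not regular})\le Ke^{-\Omega(\lambda)}.$$
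\end{lemma}

\begin{lemma}[Carrying out a move]\label{lem:move}
Let $\BB$ be a regular configuration with error matrix $E$. Let $E'$ arise from $E$ by a light move on $\{i,j\}$, and let $\tau$ exchange $i$ and $j$. Then there is a random configuration $\BB'$, whose error matrix is always $E'$, such that for all non-negative $F_1,\dots,F_b$,
$$\E\prod_aF_a(B_a')\le3\prod_aF_a^\tau(B_a).$$
\end{lemma}

The first two lemmas are elementary. The third is the main step. Its inequality is what allows it to be used many times: a move has probability $\lambda^{-\Theta(v)}$, yet it costs only a factor $3$. We now deduce the theorem.

\medskip
\noindent\emph{The start.} Choose $b$ blocks independently and uniformly, and let $r_i$ be the number containing $i$. We claim that $(r_1,\dots,r_v)$ equals $(r,\dots,r)$ with probability at least $(b+1)^{-v}$. Condition on everything except the choice between $i$ and $j$ in the active blocks. Then $r_i-r_j$ is a sum of independent uniform signs. So if $r_i\ge r_j+2$, replacing $(r_i,r_j)$ by $(r_i-1,r_j+1)$ does not decrease the probability of the vector. As $\sum_ir_i=vr$, repeating this leads to the constant vector. That vector is therefore a most likely value, which proves the claim. Let $\BB^{(0)}$ be the random sequence conditioned on this event.

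\medskip
\noindent\emph{The plan.} Independently of $\BB^{(0)}$, choose $t_0=\lceil5v\log\lambda\rceil$ independent uniform pairs. Apply the corresponding averaging moves to the error matrix of $\BB^{(0)}$. Initially $\Phi\le v^2b^2\le\lambda^8$, so at the end
$$\E\Phi\le(1-2/v)^{t_0}\lambda^8+v^2/4\le v^2/2 .$$
Thus $\Phi\le v^2$ with probability at least $1/2$. In that case append the moves given by Lemma \ref{lem:plan}(ii), chosen by some fixed rule. We obtain a list of $O(v\log\lambda)$ light moves, determined by $\BB^{(0)}$ and the random pairs. With probability at least $1/2$ it ends at the zero matrix.

\medskip
\noindent\emph{The execution.} Carry out the moves in order by Lemma \ref{lem:move}, using fresh randomness each time. Stop when the list is exhausted or the current configuration is not regular. Let $\mathcal R_t$ be the event that at least $t$ moves are carried out, and let $\BB^{(t)}$ be the configuration after $t$ moves. We claim that for all non-negative $F_1,\dots,F_b$,
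\begin{equation}\label{eq:dom}
\E\,1_{\mathcal R_t}\prod_aF_a(B_a^{(t)})\le\lambda^{O(v)}\prod_a\|F_a\|_L .
\end{equation}

To see this, condition on the $t_0$ random pairs. Only $O(v)$ further moves are made, so there are $v^{O(v)}$ possibilities for the sequence $\tau_1,\dots,\tau_t$ of transpositions used. Fix one of them. Whether a given move is carried out, and on which pair, is known before that move is made. So we may apply Lemma \ref{lem:move} to the moves $t,t-1,\dots,1$ in turn. The contribution of our sequence is at most
$$3^t\,\E\prod_a\tilde F_a(B_a^{(0)})\le3^t(b+1)^v\prod_a\|\tilde F_a\|_1,\qquad\text{where }\tilde F_a=(\cdots(F_a^{\tau_t})^{\tau_{t-1}}\cdots)^{\tau_1}.$$
Since $\|\tilde F_a\|_1\le\|\tilde F_a\|_L=\|F_a\|_L$ and $t=O(v\log\lambda)$, this proves \eqref{eq:dom}.

As $L\le2$, we can combine \eqref{eq:dom} with Lemma \ref{lem:reg} and sum over $t$. The probability of ever meeting a configuration that is not regular is at most $\lambda^{O(v)}e^{-\Omega(\lambda)}\le1/4$. So the process ends with a design with probability at least $1/4$.

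Finally, take each $F_a$ in \eqref{eq:dom} to be the indicator of a single block, and sum over $t$. Any given design is produced with probability at most $\lambda^{O(v)}\binom vk^{-b/L}$. Hence the number of designs is at least
$$e^{-O(\omega\lambda)}\binom vk^{(1-C_1\omega)b}.$$
Since $\lambda\le b$, the theorem follows. \qed

\section{Proof of Lemma \ref{lem:plan}}

Suppose that $E$ is supported on $I\times I$, where $|I|=n$, and let $i,j\in I$. The vector $d^0=(E_{il}-E_{jl})_{l\in J}$ has coordinate sum zero, so it has an even number of odd coordinates. Let $d$ be $0$ where $d^0$ is even and $\pm1$ where $d^0$ is odd, with equally many signs of each kind. The averaging move is given by $\delta=(d^0-d)/2$. Its target is $d$, and $|d|^2\le n$, so it is light. It keeps the support inside $I\times I$, and
$$\Phi(E')=\Phi(E)-\tfrac12|d^0|^2+\tfrac12|d|^2 .$$
For each $l\in I$, the $n-1$ numbers $E_{il}$ with $i\in I\setminus\{l\}$ sum to zero. So the sum of $(E_{il}-E_{jl})^2$ over the pairs $\{i,j\}\subset I\setminus\{l\}$ equals $(n-1)\sum_iE_{il}^2$. Hence the average of $|d^0|^2$ over the pairs in $I$ is $4\Phi(E)/n$. For a random pair in $I$ we get
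\begin{equation}\label{eq:avg}
\E\Phi(E')\le(1-2/n)\Phi(E)+n/2 .
\end{equation}
Taking $I=[v]$ proves (i).

For (ii), suppose that $n\ge4$ and $\Phi(E)\le n^2$. We show that $O(1)$ light moves lead to the same situation with $n-1$ in place of $n$. This is enough, because a matrix in $\mathcal E$ supported on three points is zero.

The squared norms of the rows sum to at most $2n^2$. So there are three points $i,j,l\in I$ whose rows have squared norm at most $2n^2/(n-2)\le4n$. Let $x$ be a fourth point of $I$. We make two moves.
\begin{itemize}
\item Move on $\{i,l\}$ with $\delta_j=E_{ij}$, $\delta_x=-E_{ij}$ and all other coordinates zero. Afterwards the entry in position $(i,j)$ is zero, and the rows $i,j,l$ have norm at most $5\sqrt n$.
\item Move on $\{i,j\}$ with $\delta$ equal to the current row $i$, restricted to $J$. This vector has sum zero because the $(i,j)$ entry vanishes. Afterwards row $i$ is zero, and the rows $j,l$ have norm at most $10\sqrt n$ and $13\sqrt n$ respectively.
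\end{itemize}
Both targets have norm at most $10\sqrt n$, so both moves are light. Up to symmetry, only entries in the rows $i,j,l$ have changed. So the new matrix is supported on $I\setminus\{i\}$ and has $\Phi\le n^2+O(n)$.

As long as $\Phi>(n-1)^2$, inequality \eqref{eq:avg} provides an averaging move inside $I\setminus\{i\}$ that decreases $\Phi$ by at least $n-1$. After $O(1)$ such moves we have $\Phi\le(n-1)^2$. \qed

\section{Proof of Lemma \ref{lem:reg}}

There are fewer than $\lambda^2$ pairs, so it is enough to treat one pair $\{i,j\}$. A uniformly random block is active with probability $q=2k(v-k)/(v(v-1))$. Given that it is active, its vector $z$ is uniform on the slice. We have
$$bqp=2\lambda\,\frac{v-k}{v-2}\in[\lambda,2\lambda].$$
Both test functions below are equal to $1$ on blocks that are not active. All probabilities are restricted to the event $\mathcal R$.

\medskip
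\noindent\emph{Rich frequencies.} Fix $\theta$ with $\|\theta\|_*\ge1/10$, and let $F=\exp(-\sin^2(\pi\theta\cdot h(z)))$ on active blocks. Since $e^{-2x}\le1-x/2$ on $[0,1]$, Lemma \ref{lem:inverse} gives
$$\|F\|_2^b\le\Big(1-\frac{qp}{5000}\Big)^{b/2}\le e^{-10c\lambda}.$$
By Markov's inequality, $D(\theta)\le2c\lambda$ with probability at most $Ke^{-8c\lambda}$.

The function $D$ is $\lambda^4$-Lipschitz and periodic modulo $\Gamma^*\supset A^{-1}\Z^J$. The torus $\R^J/A^{-1}\Z^J$ has a $\lambda^{-4}$-net of size $\lambda^{O(v)}$. So outside an event of probability $Ke^{-\Omega(\lambda)}$,
$$D(\theta)\ge c\lambda\quad\text{whenever }\|\theta\|_*\ge1/8 .$$
The remaining frequencies are handled by dilation. By periodicity we may assume that $0<|\theta|<1/8$. Choose an integer $n$ with $1/8\le|n\theta|\le1/4$. The points of $\Gamma^*$ are $1/\sqrt2$-separated, so $\|n\theta\|_*=|n\theta|$. Since $\sin^2(nx)\le n^2\sin^2x$, we get $D(\theta)\ge c\lambda/n^2\ge c\lambda|\theta|^2$. This proves \eqref{eq:R1}.

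\medskip
\noindent\emph{Outliers.} Fix a unit vector $\theta$, and let $F=\exp\big(((\theta\cdot h(z))^2-R)_+/16\big)$ on active blocks. By Lemma \ref{lem:tail},
$$\|F\|_2^2-1\le q\int_0^\infty\tfrac18e^{x/8}\cdot3pe^{-(R+x)/4}\,dx=3qpe^{-R/4}.$$
Hence $\|F\|_2^b\le\exp(3\lambda e^{-R/4})\le e^{\eta\lambda/64}$. By Markov's inequality, the left side of \eqref{eq:R2} exceeds $\eta\lambda/2$ with probability at most $Ke^{-\eta\lambda/64}$. That left side is $\lambda^4$-Lipschitz on the unit sphere. A union bound over a $\lambda^{-4}$-net, of size $\lambda^{O(v)}$, completes the proof. \qed

\section{Proof of Lemma \ref{lem:move}}

We choose the signs uniformly among those that give the target. The main work is to show that this conditioning barely increases the exponential moments of the signs.

\subsection{Reduction to signs}

Given $\eps\in\{\pm1\}^S$, modify each active block $B_a$ so that it contains $i$ if $\eps_a=1$ and $j$ if $\eps_a=-1$. Let $d$ be the target of the move, and let $\mathcal A$ be the set of $\eps$ with
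$$\sum_{a\in S}\eps_az_a=d .$$
Suppose that $\eps\in\mathcal A$. Summing the coordinates gives $\sum_a\eps_a=0$, so $i$ and $j$ still lie in $r$ blocks each. The modification preserves $E_{il}+E_{jl}$ for $l\in J$, and it makes $E_{il}-E_{jl}$ equal to $d_l$. No other entry changes. So the result is a configuration with error matrix $E'$.

For $m\in[-1,1]^S$, let $P_m$ be the probability of $\mathcal A$ when the signs are independent with means $m_a$. We will prove that
\begin{equation}\label{eq:goal}
P_0\ge\lambda^{-5v}\qquad\text{and}\qquad P_m\le3e^{O(\omega|m|^2)}P_0\quad\text{for all }m .
\end{equation}

Let us first see why this is enough. By \eqref{eq:goal}, $\mathcal A$ is not empty. Let $\eps$ be uniform on $\mathcal A$, and let $\BB'$ be the resulting configuration. For $x\in\R^S$ and $m_a=\tanh x_a$,
$$\E e^{x\cdot\eps}=\frac{P_m}{P_0}\prod_a\cosh x_a\le3\prod_ae^{O(\omega\tanh^2x_a)}\cosh x_a .$$
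Comparing derivatives shows that $y\tanh y-\log\cosh y\ge\frac12\tanh^2y$ for all $y$. So for real $y$ and $t\ge1$, the derivative of $t^{-1}\log\cosh(ty)$ in $t$ is at least $(\tanh^2y)/(2t^2)$. Integrating over $1\le t\le L$ gives
$$\tfrac1L\log\cosh(Ly)\ge\log\cosh y+\tfrac12C_1\omega\tanh^2y .$$
If $C_1$ is large, we conclude that $\E e^{x\cdot\eps}\le3\prod_a\cosh(Lx_a)^{1/L}$.

A positive function of one sign is a constant multiple of $e^{x_a\eps_a}$, and a block that is not active is fixed by $\tau$. So this is the inequality of the lemma for positive $F_a$. The non-negative case follows by continuity.

\subsection{The Fourier integral}

Since $d\perp\one$, we have $Ad=d$, and $\mathcal A$ is the event that $\sum_a\eps_ah_a=d$. Let $\eps^0$ be the signs of $\BB$ itself. Then $\sum_a\eps^0_ah_a=d+2\delta$, so for every $\eps$,
$$\frac12\Big(\sum_a\eps_ah_a-d\Big)=\sum_a\frac{\eps_a-\eps^0_a}2\,h_a+\delta\in\Gamma .$$
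Let $\mathcal V$ be the Voronoi cell of $\Gamma^*$, so that $\operatorname{vol}\mathcal V\le\lambda$, and write $g_a=\pi\theta\cdot h_a$. Fourier inversion on $\Gamma$ gives
\begin{equation}\label{eq:fourier}
P_m\operatorname{vol}\mathcal V=\int_{\mathcal V}e^{-\pi\mathrm{i}\theta\cdot d}\prod_{a\in S}(\cos g_a+\mathrm{i}m_a\sin g_a)\,d\theta .
\end{equation}
Let $\mathcal K\subset\mathcal V$ be the ball of radius $\rho=(8\pi^2R)^{-1/2}$ about the origin.

The frequencies outside $\mathcal K$ are poor. Indeed, suppose that
\begin{equation}\label{eq:smallm}
|m|^2\le\eta\lambda/R,
\end{equation}
and note that $\eta/R\le c\rho^2/2$. We have $|\cos g+\mathrm{i}m_a\sin g|^2\le\exp(m_a^2-\sin^2g)$, and $\|\theta\|_*=|\theta|$ on $\mathcal V$. So by \eqref{eq:R1}, the part of the integral over $\mathcal V\setminus\mathcal K$ has absolute value at most
\begin{equation}\label{eq:poor}
\lambda e^{-c\rho^2\lambda/4}.
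\end{equation}

\subsection{The small frequencies}

On $\mathcal K$ the product of cosines is not close to a Gaussian, and it may change sign. We compare it instead with a log-concave density.

Let $W$ be the even $C^2$ function that equals $-\log\cos g$ on $[-1,1]$ and has constant second derivative outside this interval. Then $1\le W''\le4$, so $W(g)\le2g^2$. For every real $g$ and $|m_a|\le1$,
\begin{equation}\label{eq:point}
|\cos g+\mathrm{i}m_a\sin g|\le\exp\big(-W(g)+2m_a^2g^2+8(|g|-\tfrac12)_+^2\big).
\end{equation}
For $|g|\le1$ this follows from $|\tan g|\le2|g|$. For $|g|>1$ the right side is at least $1$.

Put $Z=\int_{\mathcal K}\exp(-\sum_aW(g_a))\,d\theta$, and let $\nu$ be the probability measure on $\mathcal K$ with density $Z^{-1}\exp(-\sum_aW(g_a))$. On the cube of side $\lambda^{-4}$ centered at the origin we have $\sum_aW(g_a)\le1$. Hence $Z\ge\lambda^{-4v}$, and the quantity \eqref{eq:poor} is at most $Z/100$.

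By \eqref{eq:R1} near the origin, $\pi^2\sum_ah_ah_a^T\succeq c\lambda I$. So Theorem \ref{thm:conc} applies to $\nu$ with $\kappa=c\lambda$. As $\nu$ is symmetric, we obtain in particular
\begin{equation}\label{eq:subg}
\E_\nu e^{w\cdot\theta}\le e^{|w|^2/(2c\lambda)}\quad\text{for all }w .
\end{equation}
From \eqref{eq:R2} we get, for any weights $w_a\in[0,1]$ with $\sum_aw_a\le\eta\lambda/R$,
\begin{equation}\label{eq:rip}
\sum_aw_a(\theta\cdot h_a)^2\le2\eta\lambda|\theta|^2\quad\text{for all }\theta .
\end{equation}

The last term of \eqref{eq:point} is controlled by
$$T(\theta)=\sum_{a\in S}(|g_a|-\tfrac12)_+^2 .$$
We claim that
\begin{equation}\label{eq:T}
\nu(T>0)\le\lambda^{-10}\qquad\text{and}\qquad\E_\nu e^{16T}\le2 .
\end{equation}
By \eqref{eq:subg} and $|h_a|^2\le k$, we have $\nu(|g_a|>1/2)\le2\exp(-c\lambda/(8\pi^2k))$. Since $\lambda/k\ge(\log\lambda)/\omega$, the first bound follows by summing over $a$. As $T\le\lambda^3$ on $\mathcal K$, it also gives $\E_\nu\sqrt T\le\lambda^{-8}$.

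For the second bound, let $\theta\in\mathcal K$. If $|g_a|>1/2$, then $(\theta\cdot h_a)^2>2R|\theta|^2$ by the choice of $\rho$. By \eqref{eq:R2}, there are at most $\eta\lambda/R$ such indices $a$. Only these indices contribute to $\nabla T(\theta)$. So Cauchy--Schwarz and \eqref{eq:rip} give
$$|\nabla T|\le2\pi\sqrt{2\eta\lambda}\,\sqrt T .$$
Thus $\sqrt T$ is $\pi\sqrt{2\eta\lambda}$-Lipschitz on the convex set $\mathcal K$. By Theorem \ref{thm:conc}, we may apply \eqref{eq:square} to the scalar $Y=\sqrt{32}\,(\sqrt T-\E_\nu\sqrt T)$, with $\Sigma=64\pi^2\eta/c<1/10$. Since $16T\le Y^2+32(\E_\nu\sqrt T)^2$, this proves \eqref{eq:T}.

\subsection{Completing the proof}

First take $m=0$ in \eqref{eq:fourier}. Where $T=0$, the product $\prod_a\cos g_a$ equals $\exp(-\sum_aW(g_a))$. Elsewhere we use \eqref{eq:point}. Taking real parts,
$$P_0\operatorname{vol}\mathcal V\ge Z\Big(\E_\nu\cos(\pi\theta\cdot d)-\nu(T>0)-\E_\nu\big[e^{8T}1_{T>0}\big]-\tfrac1{100}\Big).$$
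The move is light, so \eqref{eq:subg} gives
$$\E_\nu\cos(\pi\theta\cdot d)\ge1-\frac{\pi^2|d|^2}{2c\lambda}=1-O(\omega).$$
The next two terms are $O(\lambda^{-5})$, by \eqref{eq:T} and Cauchy--Schwarz. Therefore
\begin{equation}\label{eq:P0}
P_0\operatorname{vol}\mathcal V\ge Z/2 ,
\end{equation}
and in particular $P_0\ge\lambda^{-5v}$.

Next suppose that $m$ satisfies \eqref{eq:smallm}. By \eqref{eq:fourier}, \eqref{eq:point}, \eqref{eq:T} and Cauchy--Schwarz,
$$P_m\operatorname{vol}\mathcal V\le Z\Big(\tfrac1{100}+\sqrt2\,\big(\E_\nu e^{|Y|^2}\big)^{1/2}\Big),\qquad Y=(2m_ag_a)_{a\in S}.$$
Here $Y=M\theta$, where $M$ has rows $2\pi m_ah_a$. By \eqref{eq:subg}, the hypothesis of \eqref{eq:square} holds with $\Sigma=MM^T/(c\lambda)$. Indeed, \eqref{eq:rip} with $w_a=m_a^2$ shows that $\Sigma$ has norm at most $8\pi^2\eta/c<1/4$. Moreover,
$$\operatorname{tr}\Sigma\le\frac{4\pi^2k|m|^2}{c\lambda}=O(\omega|m|^2).$$
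Together with \eqref{eq:P0}, this gives $P_m\le3e^{O(\omega|m|^2)}P_0$.

Finally, if \eqref{eq:smallm} fails, then $|m|^2=\Omega(\lambda)$, and
$$P_m/P_0\le\lambda^{5v}=e^{5\omega\lambda}\le e^{O(\omega|m|^2)}.$$
This proves \eqref{eq:goal}, and with it the lemma. \qed

\section{The remaining parameters}

Theorem \ref{thm:exist} leaves open the admissible triples with $\lambda<Cv\log v$. These include the smallest admissible $\lambda$ whenever $k\le\sqrt v$. They also include all symmetric designs, that is, those with $b=v$. By Section \ref{sec:nec}, a threshold valid for all $k$ can be lowered by at most a factor $O(\log v)$.

Our method cannot remove this factor. A move uses about $b$ random signs to fix about $v$ integers, and in the dense case each of these integers has about $\sqrt b$ likely values. So $b$ must be at least of order $v\log v$. We also do not prove that the blocks can be made distinct, and we do not treat $t$-designs with $t\ge3$.

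\end{document}
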